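# Dynamical localization for unitary Anderson models with arbitrary phase distribution

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hamza, Joye and Stolz proved dynamical localization for the unitary Anderson model when the random phases have a bounded density. We remove this assumption. In every dimension we prove spectral and dynamical localization at all band edges for every non-deterministic distribution, including Bernoulli distributions. At large disorder we prove localization of the whole spectrum whenever the distribution has no heavy atoms. The eigenfunction correlator decays exponentially almost surely, and its mean at distance $R$ is at most $C\exp(-R/\log^{4d+8}R)$. The proof also applies to the self-adjoint Anderson–Bernoulli model, where it replaces the known power-law probability bounds by nearly exponential ones.

## 1. Introduction

### 1.1 The models

Let $0<t<1$ and $r=\sqrt{1-t^2}$. On $\ell^2(\mathbb Z)$, let $U_e$ be the direct sum of the blocks $\begin{pmatrix}r&t\\-t&r\end{pmatrix}$ on the pairs $\{2k,2k+1\}$. Let $U_o$ be the direct sum of the blocks $\begin{pmatrix}r&-t\\t&r\end{pmatrix}$ on the pairs $\{2k-1,2k\}$. Put $S_0=U_eU_o$ and $S=S_0^{\otimes d}$. The spectrum of $S_0$ is $\{e^{i\vartheta}:|\vartheta|\le\lambda_0\}$, where $\lambda_0\in(0,\pi)$ and $e^{i\lambda_0}=(r+it)^2$.

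The *unitary Anderson model* of [HJS] is
$$(U_\omega\psi)(x)=\omega_x\,(S\psi)(x),\qquad x\in\mathbb Z^d,$$
where the $\omega_x$ are i.i.d. with law $\mu$ on the unit circle.

We treat in parallel the self-adjoint Anderson model
$$(H_\omega\psi)(x)=t\,(J\psi)(x)+\omega_x\psi(x).$$
Here $t>0$, $J$ is the adjacency operator of $\mathbb Z^d$, and $\mu$ is a compactly supported law on $\mathbb R$.

We write $X=X_\omega$ for either operator. Its almost sure spectrum is
$$\Sigma=\operatorname{supp}\mu\cdot\{e^{i\vartheta}:|\vartheta|\le d\lambda_0\},\qquad\text{respectively}\qquad \Sigma=\operatorname{supp}\mu+[-2dt,2dt].$$
This is a finite union of closed arcs or intervals. A *band edge* is a boundary point of $\Sigma$ in the circle or the line.

Let $|x|$ be the maximum norm on $\mathbb Z^d$. For closed $I\subset\Sigma$ put
$$Q_I(x,y)=\sup_{f\text{ Borel},\,|f|\le1}|\langle e_x,f(X)1_I(X)e_y\rangle|,\qquad \varepsilon(R)=\exp\Big(-\frac{R}{\log^{4d+8}(R+3)}\Big).$$

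**Definition.** $X$ is *localized in $I$* if there are $C,\gamma>0$ such that the following hold.

- **(L1)** Almost surely the spectrum in $I$ is pure point, and every eigenfunction with eigenvalue in $I$ decays exponentially.
- **(L2)** Almost surely there is $C_\omega<\infty$ with $Q_I(x,y)\le C_\omega e^{\log^2(2+|y|)}e^{-\gamma|x-y|}$ for all $x,y$.
- **(L3)** $\mathbb E\,Q_I(x,y)\le C\varepsilon(|x-y|)$ for all $x,y$.
- **(L4)** $\mathbb E\langle e_x,1_{\{w:|w-z|\le e^{-R}\}}(X)e_x\rangle\le C\varepsilon(R)$ for all $x$, all $z\in I$ and all $R\ge0$.

Property (L4) says that the integrated density of states is nearly Hölder continuous. Since $Q_I\le1$, (L3) and Minkowski's inequality give
$$\mathbb E\sup_{|f|\le1}\big\||x|^p f(X)1_I(X)e_y\big\|_2^s<\infty\qquad\text{for all }p,s>0.\tag{1}$$

### 1.2 Previous results

**Unitary model.** Hamza, Joye and Stolz [HJS, Theorems 3.2–3.5], building on [J], proved $\mathbb E Q_I(x,y)\le Ce^{-\gamma|x-y|}$ in three regimes: near band edges, for small $t$, and for $d=1$. They assume that $\mu$ has a bounded density. Later work on related unitary models, such as [JSW], also uses the fractional moment method, which needs a regular distribution. We know of no localization result for this model in $d\ge2$ that allows atoms.

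For $d=1$, Hamza and Stolz [HS] determined for arbitrary $\mu$ where the Lyapunov exponent is positive. Localization for the related CMV matrices with singular i.i.d. coefficients is proved in [B+, Z].

**Self-adjoint model with singular $\mu$ and $d\ge2$.** Hölder continuous laws were treated in [CKM]. After the continuum work of Bourgain and Kenig [BK], localization at the bottom of the spectrum for Bernoulli potentials was proved by Ding and Smart [DS] for $d=2$ and by Li and Zhang [LZ] for $d=3$. Li, Liu and Zhang [LLZ] recently proved it in all dimensions. Their theorem gives (L1), and gives (1) for the time evolution when $s<p_0(d)/(p/d+1/2)$. This restriction on $s$ comes from their power-law probability estimates.

At large disorder, Imbrie [Im] treated the uniform law on $N\gg1$ equally spaced points. He obtained power-law decay of the mean correlator and log-Hölder continuity of the integrated density of states. Li [Li] treated the symmetric Bernoulli law for $d=2$, away from finitely many energies.

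### 1.3 New results

**Theorem 1.** *Let $\mu$ be any probability measure on the unit circle that is not a point mass.*

*(a) For every $d\ge1$, every $t\in(0,1)$ and every band edge $z_0$, there is $\delta>0$ such that $U_\omega$ is localized in $\{z\in\Sigma:|z-z_0|\le\delta\}$.*

*(b) There is $p_d>0$, depending only on $d$, with the following property. If every atom of $\mu$ has mass at most $p_d$, then $U_\omega$ is localized in all of $\Sigma$ for $t<t_0(d,\mu)$.*

*(c) Let $d=1$ and $t\in(0,1)$. Put $\mathcal E=\operatorname{supp}\mu$ if this support consists of two antipodal points, and $\mathcal E=\emptyset$ otherwise. Then $U_\omega$ is localized in every closed $I\subset\Sigma\setminus\mathcal E$, with $\varepsilon(R)$ replaced by $e^{-cR}$.*

**Theorem 2.** *Statements (a), for every $t>0$, and (b) hold for $H_\omega$, for every compactly supported $\mu$ that is not a point mass.*

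The hypothesis on $\mu$ in (a) is optimal, since a point mass gives absolutely continuous spectrum. Part (b) covers all atomless laws, with no modulus of continuity. Part (c) is close to known one-dimensional results and is included to cover the third regime of [HJS].

Theorem 2 strengthens the localization theorems of [DS, LZ, LLZ]. It gives (L3), (L4) and all the moments in (1), and it applies to internal band edges. It also extends the localization result of [Im] to general laws with small atoms, with nearly exponential bounds.

Two limitations remain. For $d\ge2$ the exponent in (L3) loses a power of a logarithm, so for bounded densities the averaged bound of [HJS] is still sharper. Also, $p_d$ is small, so (b) does not cover Bernoulli laws.

### 1.4 Method

We use an induction on scales in the tradition of [FS], and a two-box event as in [vDK, GK]. The only unique continuation input is the elementary cone property, used for example in [LZ, Im]. The idea of removing resonances one at a time, using one influential site per annulus, is due to Imbrie [Im]. A related martingale argument appears in [LSZ].

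The new ingredient is Lemma 8. We count resonances by the index of a quadratic form on the space of local solutions. We then compare the influence of a site with the size of the solution *on the current shell*, and not with an absolute lower bound. The shells can therefore have equal widths instead of geometrically growing ones. A box of size $L$ then offers almost $L$ chances to remove a resonance, instead of about $\log L$.

## 2. Deterministic preliminaries

Put $\Lambda_L(x)=\{y:|y-x|\le L\}$ and $\Lambda_L=\Lambda_L(0)$. All scales are integers. We write $\|\psi\|_B=\sup_B|\psi|$, and $\|\psi\|_{2,B}$ for the $\ell^2(B)$ norm. Configurations take values in $\operatorname{supp}\mu$. All finite-volume events below are defined by semialgebraic conditions, so they are Borel.

Fix $z\in\Sigma$ and put $A=A_\omega=X_\omega-z$. This operator is normal, its entries vanish for $|x-y|>2$, and its row $x$ depends only on $\omega_x$. We let it act on arbitrary functions. Fix $q$ with $0<q<1-\max_v\mu\{v\}$.

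**Lemma 3.** *There is $C_0=C_0(d,\mu,q)\ge2$ such that the following hold with $M=C_0\max(t,1/t)$, for all $z\in\Sigma$.*

**(P1)** *If $(A_{\omega'}\psi)(x)=0$, then $|(A_\omega\psi)(x)|=|\omega_x-\omega'_x||\psi(x)|\le M|\psi(x)|$.*

**(P2)** *Suppose that $\omega,\omega'$ differ only at $y\in\Lambda_{R-2}(x)$, and that $A_\omega\psi=A_{\omega'}\psi'=0$ on $\Lambda_{R-2}(x)$. Then, with $\partial=\Lambda_R(x)\setminus\Lambda_{R-4}(x)$,*
$$|\omega_y-\omega_y'|\,|\psi(y)\psi'(y)|\le M\|\psi\|_{2,\partial}\|\psi'\|_{2,\partial}.$$

**(P3)** *For all $\psi$, all $x$ and every signed coordinate vector $e$,*
$$|\psi(x)|\le M\max\Big(\max_{y\in\Lambda_2(x),\ e\cdot(y-x)\ge1}|\psi(y)|,\ \|A\psi\|_{\Lambda_2(x)}\Big).$$

**(P4)** *$\mu\{v':|v'-v|\ge1/M\}\ge q$ for every $v$.*

*Proof.* (P1) is immediate. In the unitary case one uses $|(S\psi)(x)|=|\psi(x)|$.

(P4) holds because, by compactness,
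$$\sup_v\mu\{v':|v'-v|<\delta\}\longrightarrow\max_v\mu\{v\}\qquad(\delta\downarrow0).\tag{2}$$

For (P2), we may assume that $\psi,\psi'$ vanish outside $\Lambda_R(x)$. Let $P$ be multiplication by the indicator of $\Lambda_{R-2}(x)$. In the unitary case $PS\psi=Pz\bar\omega\psi$, and similarly for $\psi'$. Hence
$$\langle\psi,(S^*PS-P)\psi'\rangle=(\omega_y\overline{\omega'_y}-1)\overline{\psi(y)}\psi'(y).$$
The operator $S^*PS-P$ is self-adjoint, has norm at most 1, and annihilates $e_w$ for $w\notin\partial$. This gives (P2). In the self-adjoint case, use in the same way
$$t\langle\psi,[P,J]\psi'\rangle=(\omega_y-\omega'_y)\overline{\psi(y)}\psi'(y).$$

For (P3) in the self-adjoint case, solve the formula for $(A\psi)(x+e)$ for $\psi(x)$.

In the unitary case put $g=S\psi=\bar\omega(z\psi+A\psi)$, so that $\big||g|-|\psi|\big|\le|A\psi|$ pointwise. Write $S=S_0\otimes S'$, with $S_0$ acting on the coordinate parallel to $e$. Let $\psi_n,g_n$ be the restrictions to the layer where this coordinate equals $n$. The identity $(U_o\otimes S')\psi=(U_e^*\otimes1)g$ reads
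$$S'(t\psi_{2k-1}+r\psi_{2k})=rg_{2k}-tg_{2k+1},\qquad S'(r\psi_{2k+1}-t\psi_{2k+2})=tg_{2k}+rg_{2k+1}.$$
Any three consecutive layers are linked by one of these equations. In it, each of the two outer layers occurs exactly once, with coefficient $\pm t$. Both $S'$ and its inverse $S'^*$ have range 2 and entries bounded by 1. Solving for the appropriate outer layer gives (P3). ∎

**Definition.** A site $x$ is *$(\ell,m)$-good* if every $\psi$ with $A\psi=0$ on $\Lambda_{\ell-2}(x)$ satisfies
$$|\psi(x)|\le M^{-m\ell}\|\psi\|_{\Lambda_\ell(x)}.$$
Otherwise it is *$(\ell,m)$-bad*. This depends only on $z$ and on $\omega$ in $\Lambda_{\ell-2}(x)$. Put
$$p(\ell,m)=p_z(\ell,m)=\sup_x\mathbb P(x\text{ is }(\ell,m)\text{-bad}).$$

**Lemma 4.** *Let $\ell$ be large, depending only on $d$, and let $m\ell\ge1$. If $x$ is $(\ell,m)$-good, then every $\psi$ satisfies*
$$|\psi(x)|\le M^{-m\ell}\|\psi\|_{\Lambda_\ell(x)}+M^{3\ell}\|A\psi\|_{\Lambda_{\ell-2}(x)}.\tag{3}$$
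*If $R$ is a multiple of $\ell$ and all sites of $\Lambda_R(x)$ are $(\ell,m)$-good, then*
$$|\psi(x)|\le M^{-mR}\|\psi\|_{\Lambda_R(x)}+2M^{3\ell}\|A\psi\|_{\Lambda_R(x)}.\tag{4}$$

*Proof.* Let $B=\Lambda_{\ell-2}(x)$ and let $\phi$ be supported in $B$. Applying (P3) at most $2\ell$ times in a fixed direction gives $\|\phi\|_\infty\le M^{2\ell}\|A\phi\|_\infty$. By normality,
$$\|\phi\|_2\le|B|^{1/2}M^{2\ell}\|A^*\phi\|_2.$$
So $1_BA:\ell^2(\mathbb Z^d)\to\ell^2(B)$ has a right inverse of norm at most $|B|^{1/2}M^{2\ell}$.

Hence there is $u$ with $Au=A\psi$ on $B$ and $\|u\|_\infty\le|B|M^{2\ell}\|A\psi\|_B$. Apply goodness to $\psi-u$ and use $2|B|\le2^\ell\le M^\ell$. This proves (3). Iterating (3), with $M^{-m\ell}\le1/2$, gives (4). ∎

## 3. The induction step

Put $\kappa=4d+7$.

**Proposition 5.** *There is $\ell_0=\ell_0(d,q)$, independent of $M$ and $z$, with the following property. Suppose that $\ell\ge\ell_0$, that $1/\ell\le m\le1$, and that*
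$$L\ge\ell^\kappa,\qquad|\Lambda_L|\le2^\ell,\qquad|\Lambda_L|\,p(\ell,m)\le e^{-1}.$$
*Then*
$$p(L,m-3\ell^{-2})\le2\exp(-L/\ell^\kappa).$$

The proof is the same around every site, so we treat the origin. In this section "good" and "bad" refer to $(\ell,m)$, and $\ell$ is large in terms of $d$ and $q$. On subsets of $\Lambda_L$, the $\ell^2$ norm is at most $M^\ell$ times the sup norm.

### 3.1 Shells

Put $W=\ell^3$, $R_j=jW$ and $n=\lfloor L/W\rfloor$. For $0\le j\le n$ define
$$\Gamma_j=\{x:R_j-\ell<|x|\le R_j\},\qquad a_j=a_j(\psi)=\|\psi\|_{2,\Gamma_j}.$$
Thus $a_0=|\psi(0)|$. For $1\le j\le n$ let
$$\mathcal S_j=\{\psi\in\mathbb C^{\Lambda_{R_j}}:A\psi=0\text{ on }\Lambda_{R_j-2}\},\qquad\mathcal F_j=\sigma(\omega_x:|x|\le R_j).$$
The space $\mathcal S_j$ is determined by $\mathcal F_j$, and restriction maps $\mathcal S_{j+1}$ into $\mathcal S_j$.

For $1\le j<n$ let
$$Z_j=\{x:R_{j-1}<|x|\le R_{j+1}-\ell\}$$
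be the region between $\Gamma_{j-1}$ and $\Gamma_{j+1}$. Let $\beta_j$ be the number of bad sites in $Z_j$. It is $\mathcal F_{j+1}$-measurable. Finally put $\eta=M^{-mW+2\ell}$. Since $mW\ge\ell^2$, we have $\eta<1$.

**Lemma 6.** *(i) If $0\le j<n$ and $\psi\in\mathcal S_{j+1}$, then*
$$a_j\le M^{W+\ell}a_{j+1},\qquad a_j\le M^{2\ell}\max_{R_j<|x|\le R_{j+1}}|\psi(x)|.\tag{5}$$

*(ii) Let $i<k$, and let $\psi\in\mathcal S_k$ vanish at the bad sites of $G=\{R_i<|x|\le R_k-\ell\}$. Then, for $x\in G$,*
$$|\psi(x)|\le M^{-m\operatorname{dist}(x,\Gamma_i\cup\Gamma_k)}\max(a_i,a_k).$$

*(iii) If $1\le j<n$ and $\psi\in\mathcal S_{j+1}$ vanishes at the bad sites of $Z_j$, then*
$$a_j\le\eta\max(a_{j-1},a_{j+1}).\tag{6}$$

*Proof.* (i) Take $x\in\Gamma_j$ and choose $e$ with $e\cdot x=|x|$. Repeated use of (P3) gives a path from $x$ with steps of length at most 2. At each step the $e$-coordinate increases by at least 1, and $|\psi|$ drops by at most a factor $M$. The path leaves $\Lambda_{R_j}$ within $\ell$ steps and enters $\Gamma_{j+1}$ within $W$ steps. Until it enters $\Gamma_{j+1}$, the term involving $A\psi$ in (P3) vanishes. This gives (5).

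(ii) For each $x\in G$ there is $x'\in\Lambda_\ell(x)\subset G\cup\Gamma_i\cup\Gamma_k$ with $|\psi(x)|\le M^{-m\ell}|\psi(x')|$. At good sites this is the definition, and at bad sites it is trivial. Iterate until the chain leaves $G$. If it never does, then $\psi(x)=0$.

(iii) Apply (ii), using $\operatorname{dist}(\Gamma_j,\Gamma_{j\pm1})\ge W-\ell$ and $m\le1$. ∎

### 3.2 Decaying modes

Let $N_j$ be the largest dimension of a subspace of $\mathcal S_j$ on which the Hermitian form
$$\mathfrak q_j=a_{j-1}^2-a_j^2$$
is positive definite. It counts the solutions that are still decaying at shell $j$, and it is $\mathcal F_j$-measurable. Since $a_0^2$ has rank one, $N_1\le1$.

**Lemma 7.** *If $\psi\in\mathcal S_{j+1}$ vanishes at the bad sites of $Z_j$ and $\mathfrak q_{j+1}(\psi)>0$, then $0<a_j\le\eta a_{j-1}$. In particular $\mathfrak q_j(\psi)>0$. Consequently*
$$N_{j+1}\le N_j+\beta_j.\tag{7}$$

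*Proof.* The first claim follows from (6), because $a_{j+1}<a_j$ and $\eta<1$.

Take a $\mathfrak q_{j+1}$-positive subspace of dimension $N_{j+1}$, and impose the $\beta_j$ linear conditions of vanishing at the bad sites of $Z_j$. By the first claim, the resulting subspace restricts injectively to a $\mathfrak q_j$-positive subspace of $\mathcal S_j$. ∎

### 3.3 A mode is lost with definite probability

For $1\le j\le n-2$ let
$$E_j=\{\beta_j=\beta_{j+1}=0,\ N_{j+2}=N_j\ge1\}\in\mathcal F_{j+2}.$$

**Lemma 8.** *$\mathbb P(E_j\mid\mathcal F_j)\le1-\rho$, where $\rho=\ell^{-3d-1}$.*

*Proof.* Fix the configuration in $\Lambda_{R_j}$. This fixes $\mathcal S_j$ and $N_j$. Put $F=\Lambda_{R_{j+2}}\setminus\Lambda_{R_j}$, and let $E$ be the set of configurations on $F$ for which $E_j$ occurs. We may assume $E\ne\emptyset$.

By diagonalizing $\mathfrak q_j$, choose a subspace $\mathcal N\subset\mathcal S_j$ of codimension $N_j$ on which $\mathfrak q_j\le0$. Fix $\xi\in\mathcal S_j\setminus\mathcal N$.

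**Step 1: one mode for each $\omega\in E$.** Choose a $\mathfrak q_{j+2}$-positive subspace of $\mathcal S_{j+2}(\omega)$ of dimension $N_j$. By Lemma 7, applied twice, it restricts injectively to a $\mathfrak q_j$-positive subspace of $\mathcal S_j$. This image meets $\mathcal N$ only in 0, so it is a complement of $\mathcal N$. Hence the chosen subspace contains a nonzero $\psi_\omega$ with
$$\psi_\omega|_{\Lambda_{R_j}}\in\xi+\mathcal N.$$

Put
$$b_\omega=\|\psi_\omega\|_F,\qquad\Theta=M^{4\ell},\qquad\tau=M^{-mW+4\ell}\le\Theta^{-20}.$$
By Lemma 7 and (5),
$$0<a_j(\psi_\omega)\le M^{2\ell}b_\omega,\qquad a_{j+2}(\psi_\omega)<a_{j+1}(\psi_\omega)\le\eta\,a_j(\psi_\omega)\le\tau b_\omega.\tag{8}$$

Choose $x_\omega\in F$ with $|\psi_\omega(x_\omega)|=b_\omega$. By (8), $x_\omega\notin\Gamma_{j+2}$. A site $x$ with $R_j+\ell<|x|\le R_{j+2}-\ell$ is good and has $\Lambda_\ell(x)\subset F$, so it cannot be a maximum point either. Thus
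$$R_j<|x_\omega|\le R_j+\ell.\tag{9}$$

**Step 2: comparing two configurations.** Let $\omega,\omega'\in E$ and put $u=\psi_\omega-\psi_{\omega'}$. The restriction of $u$ to $\Lambda_{R_j}$ lies in $\mathcal N$. Therefore
$$a_{j-1}(u)\le a_j(u)\le M^{2\ell}(b_\omega+b_{\omega'}).$$
Apply Lemma 6(ii) between $\Gamma_{j-1}$ and $\Gamma_j$, and use the trivial bound on $F$. This gives
$$|u(y)|\le M^{2\ell}(b_\omega+b_{\omega'})\qquad\text{for }R_{j-1}<|y|\le R_{j+2}.$$

Now let $R_j<|x|\le R_{j+1}$. The box $\Lambda_{W-\ell}(x)$ lies in $Z_j\cup Z_{j+1}$, so all its sites are good for $\omega$. On this box, (P1) gives
$$|(A_\omega u)(y)|=|\omega_y-\omega'_y|\,|\psi_{\omega'}(y)|.$$
Apply (4) to $u$ with $R=W-\ell$. Since $M^{-m(W-\ell)+2\ell}\le\tau$ and $1+2M^{3\ell+1}\le\Theta$, we obtain
$$|\psi_\omega(x)|\le\tau(b_\omega+b_{\omega'})+\Theta\|\psi_{\omega'}\|_{D(x)},$$
where
$$D(x)=\{x\}\cup\{y\in\Lambda_{W-\ell}(x):\omega_y\ne\omega'_y\}\subset F.$$

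Taking $x=x_\omega$ gives $b_\omega\le2\Theta b_{\omega'}$. By symmetry, $b_{\omega'}\le2\Theta b_\omega$. Substituting this back, we find for all $\omega,\omega'\in E$ and $R_j<|x|\le R_{j+1}$ that
$$|\psi_\omega(x)|\le\Theta^{-18}b_\omega+\Theta\|\psi_{\omega'}\|_{D(x)}.\tag{10}$$

**Step 3: all these modes are large on one small set.** Fix $\omega^*\in E$ and put
$$T=F\cap\Lambda_{W-\ell}(x_{\omega^*}).$$
Then $|T|\le(2W)^d$, and $T\subset\{R_j<|y|\le R_{j+1}\}$ by (9).

For any $\omega\in E$, apply (10) to the pair $(\omega^*,\omega)$ at $x=x_{\omega^*}$. It shows that some $y=y(\omega)\in T$ satisfies
$$|\psi_\omega(y)|\ge\frac{b_{\omega^*}}{2\Theta}\ge\frac{b_\omega}{4\Theta^2}\ge\Theta^{-3}b_\omega.$$

**Step 4: changing that site leaves $E$.** Suppose that $\omega'\in E$ differs from $\omega$ only at $y=y(\omega)$. Then $D(y)=\{y\}$, so (10) gives $|\psi_{\omega'}(y)|\ge\Theta^{-5}b_\omega$. Now (P2) on $\Lambda_{R_{j+2}}$ and (8) give
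$$|\omega_y-\omega'_y|\,\Theta^{-8}b_\omega^2\le M\tau^2b_\omega b_{\omega'}\le2M\Theta^{-39}b_\omega^2.$$
Hence $|\omega_y-\omega'_y|<1/M$. So every change of $\omega_y$ by at least $1/M$ takes $\omega$ out of $E$.

For $y\in T$, let $g_y(\omega)$ be the probability that resampling $\omega_y$ from $\mu$ produces a configuration outside $E$. Under the product measure on $F$, the mean of $g_y$ is $\mathbb P(E^c)$. By (P4) and the preceding paragraph, $\sum_{y\in T}g_y\ge q$ on $E$. Thus $q\,\mathbb P(E)\le|T|\,\mathbb P(E^c)$, and
$$\mathbb P(E^c)\ge\frac{q}{q+(2\ell^3)^d}\ge\rho.\qquad∎$$

### 3.4 Proof of Proposition 5

Put $K=\lceil L/\ell^\kappa\rceil\le2L/\ell^\kappa$ and $\mathsf B=\sum_{j=1}^{n-1}\beta_j$.

**There are few bad sites.** If $\Lambda_L$ contains at least $K(4\ell+1)^d$ bad sites, then it contains $K$ bad sites at mutual distances greater than $2\ell$. By independence, this has probability at most $(|\Lambda_L|p(\ell,m))^K\le e^{-K}$. Each site lies in at most two of the $Z_j$. So, outside an event of probability at most $e^{-K}$,
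$$\mathsf B\le2K(4\ell+1)^d.\tag{11}$$

**Few shells carry a decaying mode.** Let $j$ range over the odd integers in $[1,n-2]$. Put
$$O_j=1_{\{N_j\ge1\}},\qquad O_j'=O_j1_{E_j^c}.$$
We claim that
$$O_j'\le N_j-N_{j+2}+2(\beta_j+\beta_{j+1}).$$
If $\beta_j+\beta_{j+1}\ge1$, the right side is at least 1 by (7). Otherwise $N_{j+2}\le N_j$, with strict inequality when $O'_j=1$. This proves the claim. Summing it gives $\sum O'_j\le1+2\mathsf B$.

By Lemma 8 and the inequality $1-\rho(1-e^{-1})\le e^{-\rho/2}$,
$$\mathbb E\big[\exp(\tfrac\rho2O_j-O_j')\mid\mathcal F_j\big]\le1.$$
The variable $O'_j$ is $\mathcal F_{j+2}$-measurable. Successive conditioning and Markov's inequality therefore give
$$\tfrac\rho2\sum O_j\le\sum O'_j+K\tag{12}$$
outside an event of probability at most $e^{-K}$.

Assume (11) and (12) from now on. Then $\sum O_j\le C_dK\ell^{4d+1}$.

**Every solution grows.** Call an odd $j$ *free* if $N_j=\beta_j=\beta_{j+1}=0$. Let $A\psi=0$ on $\Lambda_{L-2}$. For free $j$ we have $a_{j-1}\le a_j$, because $N_j=0$. Applying (6) twice then gives
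$$a_j\le\eta a_{j+1},\qquad a_{j+1}\le\eta a_{j+2}.$$
So $a_i\le\eta a_{i+1}$ for all $i\in\{0,\dots,n-1\}$ with $s$ exceptions, where
$$s\le2+2\Big(\sum O_j+\mathsf B\Big)\le C_dK\ell^{4d+1}.$$
For the exceptional indices we use (5). This yields
$$|\psi(0)|\le\eta^{n-s}M^{(W+\ell)s}a_n\le M^{-mWn+2\ell n+3Ws+\ell}\|\psi\|_{\Lambda_L}.$$
Here $mWn\ge mL-W$ and $2\ell n\le2L/\ell^2$. Moreover,
$$W+3Ws+\ell\le C_dK\ell^{4d+4}\le2C_dL\ell^{-3}\le L\ell^{-2}.$$
Thus the origin is $(L,m-3\ell^{-2})$-good with probability at least $1-2e^{-K}$. ∎

## 4. From one scale to localization

**Proposition 9.** *After enlarging $\ell_0(d,q)$, the following holds. Suppose that for some $\ell_1\ge\ell_0$,*
$$p_z(\ell_1,2/\ell_1)\le\ell_1^{-3d\kappa}.\tag{13}$$
*Then, with $m=1/\ell_1$, for all $L\ge L_0(d,\ell_1)$,*
$$p_z(L,m)\le2\exp\Big(-\frac{L}{2\log^{\kappa+1/2}L}\Big).\tag{14}$$

*Proof.* Put $\ell_{k+1}=\ell_k^{2\kappa}$, $m_1=2/\ell_1$ and $m_{k+1}=m_k-3\ell_k^{-2}$. Then $m_k\ge7/(4\ell_1)$ for all $k$.

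If $p(\ell_k,m_k)\le\ell_k^{-3d\kappa}$, then Proposition 5 applies to the scales $(\ell_k,\ell_{k+1})$. It gives
$$p(\ell_{k+1},m_{k+1})\le2e^{-\sqrt{\ell_{k+1}}}\le\ell_{k+1}^{-3d\kappa}.$$
By induction, this holds for every $k\ge1$.

If $k\ge2$ and $\ell_{k+1}\le L\le\ell_{k+2}$, then $|\Lambda_L|\le3^d\ell_k^{4d\kappa^2}$. So Proposition 5 also applies to $(\ell_k,L)$. Hence $p(L,7/(4\ell_1))\le2e^{-\sqrt L}$ for all $L\ge\ell_3$.

For large $L$ we may now apply Proposition 5 with $\ell=\lceil\log^3L\rceil$. This gives
$$p(L,3/(2\ell_1))\le2\exp\big(-L/\lceil\log^3L\rceil^\kappa\big).$$
This bound permits a last application, with $\ell=\lceil(\log L)^{1+1/(2\kappa)}\rceil$, which gives (14). ∎

**Proposition 10.** *Let $I\subset\Sigma$ be a closed interval or a proper closed arc. Suppose that (14) holds for some $m\in(0,1]$, all $z\in I$ and all $L\ge L_0$. Then $X$ is localized in $I$. If moreover $\sup_{z\in I}p_z(L,m)\le Ce^{-cL}$, then $\varepsilon(R)$ may be replaced by $e^{-c'R}$.*

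*Proof.* **The exceptional sets.** Let $L$ be large and put $V=|\Lambda_L|$. Define a positive definite matrix $K_x(z)$ on $\mathbb C^{\Lambda_L(x)}$ by
$$\langle\psi,K_x(z)\psi\rangle=M^{-2mL}\|\psi\|_2^2+M^{6L}\|(X-z)\psi\|^2_{2,\Lambda_{L-2}(x)}.$$
Put
$$G_x(z)=\langle e_x,K_x(z)^{-1}e_x\rangle=\max_{\psi\ne0}\frac{|\psi(x)|^2}{\langle\psi,K_x(z)\psi\rangle},\qquad B_x=\{z\in I:G_x(z)\ge3\}.$$
If $x$ is $(L,m)$-good at $z$, then $G_x(z)\le2$ by (3). So $\mathbb P(z\in B_x)\le p_z(L,m)$. On the other hand, if $z\in I\setminus B_x$, then every solution of $X\psi=z\psi$ satisfies
$$|\psi(x)|\le2M^{-mL}\|\psi\|_{2,\Lambda_L(x)}.\tag{15}$$

By Cramer's rule, $(G_x-3)\det K_x$ is a real trigonometric polynomial in $\arg z$ of degree at most $V$. In the self-adjoint case it is a real polynomial in $z$ of degree at most $2V$. Hence $B_x$ has at most $2V+1$ components, each a closed arc, a closed interval or a point.

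**Two boxes.** Let $|x-y|$ be large and take $L=\lfloor|x-y|/2\rfloor$. Then $B_x$ and $B_y$ are independent. If they intersect, the left endpoint of a component of one of them lies in the other. Conditioning on each set in turn gives
$$\mathbb P(B_x\cap B_y\ne\emptyset)\le2(2V+1)\sup_{z\in I}p_z(L,m)\le C\varepsilon(|x-y|).\tag{16}$$

**The correlator.** Let $\sigma_{wy}=\langle e_w,1_{(\cdot)}(X)e_y\rangle$ be the spectral measures. They have total variation at most 1, and $Q_I(x,y)=|\sigma_{xy}|(I)$. Also $\sigma_{wy}\ll\sigma_{yy}$; call the density $\psi_z(w)$.

The identity $\sum_{w'}X(w,w')\,d\sigma_{w'y}=z\,d\sigma_{wy}$ shows that $X\psi_z=z\psi_z$ for $\sigma_{yy}$-almost every $z$. Integrating (15) gives
$$|\sigma_{xy}|(I\setminus B_x)\le2M^{-mL}\sum_{w\in\Lambda_L(x)}|\sigma_{wy}|(I)\le2VM^{-mL}.$$
The same bound holds on $I\setminus B_y$, since $|\sigma_{xy}|=|\sigma_{yx}|$. So $Q_I(x,y)\le4VM^{-mL}$ when $B_x\cap B_y=\emptyset$. By (16), there are $C,\gamma>0$ such that, for all $x,y$,
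$$\mathbb P\big(Q_I(x,y)>e^{-\gamma|x-y|}\big)\le C\varepsilon(|x-y|).\tag{17}$$

**(L3) and (L2).** Since $Q_I\le1$, (17) gives (L3). The right side of (17) is summable over the pairs with $\gamma|x-y|\ge\log^2(2+|y|)$. The Borel–Cantelli lemma gives (L2) for these pairs. For the other pairs (L2) is trivial.

**(L1).** Fix $\omega$ satisfying (L2). Let $\phi$ be the projection of $1_I(X)e_y$ onto the continuous subspace, and let $\phi_s$ be its time evolution. Then $|\phi_s(x)|\le Q_I(x,y)$, which is square summable in $x$. By Wiener's theorem, the time average of each $|\phi_s(x)|^2$ tends to 0. Dominated convergence gives $\|\phi\|_2=0$. So the spectrum in $I$ is pure point.

By (16) and Borel–Cantelli, almost surely for every $y$ we have $B_x\cap B_y=\emptyset$ for all distant $x$. By (15), every normalized eigenfunction with eigenvalue in $I$ then satisfies
$$\min(|\psi(x)|,|\psi(y)|)\le2M^{-m\lfloor|x-y|/2\rfloor}.$$
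Choosing $y$ with $\psi(y)\ne0$ proves exponential decay.

**(L4).** Let $R$ be large and take $L=\lfloor R/(4\log M)\rfloor$. Put $\psi=1_{\{w:|w-z|\le e^{-R}\}}(X)e_x$. If $x$ is $(L,m)$-good at $z$, then (3) gives
$$\psi(x)\le M^{-mL}+M^{3L}e^{-R}\le2M^{-mL}.$$
Hence $\mathbb E\psi(x)\le2M^{-mL}+p_z(L,m)\le C\varepsilon(R)$.

An exponential bound on $p_z$ passes through the same estimates and gives the last assertion. ∎

Localization is preserved under finite unions of sets $I$. So for parts (a) and (b) it remains to verify (13) at a single scale, uniformly for $z\in I$. Note that $(\ell,2/\ell)$-goodness asks only for the factor $M^{-2}$.

## 5. The initial estimates

### 5.1 Large disorder: part (b) of Theorems 1 and 2

Take $q=1/4$, $\ell_1=\ell_0(d,1/4)$ and $p_d=\frac12\,9^{-d}\ell_1^{-3d\kappa}$. By (2), there is $\delta>0$ such that $\mu\{v:|v-z|<\delta\}\le2p_d$ for all $z$. So, with probability at least $1-\ell_1^{-3d\kappa}$, we have $|\omega_y-z|\ge\delta$ for all $y\in\Lambda_4(x)$.

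The entries of $S-1$ are $O(t)$. In both models, $(A\psi)(y)=0$ therefore implies
$$|\omega_y-z||\psi(y)|\le C_dt\|\psi\|_{\Lambda_2(y)}.$$
On the event above, three iterations give $|\psi(x)|\le(C_dt/\delta)^3\|\psi\|_{\Lambda_6(x)}$. For small $t$ this factor is less than $M^{-2}=t^2/C_0^2$. Thus (13) holds for all $z\in\Sigma$. ∎

### 5.2 Band edges: part (a) of Theorems 1 and 2

Constants in this subsection may depend on $d,t,\mu,z_0$.

We may assume that $z_0$ is an upper edge, meaning that the gap follows $z_0$ in the positive direction. Indeed, complex conjugation exchanges upper and lower edges in the unitary case. In the self-adjoint case, use $H\mapsto-H$ followed by conjugation with $(-1)^{x_1+\dots+x_d}$. Both operations give a model of the same type, with $\mu$ reflected.

Then $z_0=v_0e^{id\lambda_0}$, respectively $z_0=v_0+2dt$, for some $v_0\in\operatorname{supp}\mu$. Put
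$$\mathcal R=\{x:|\omega_x-v_0|\ge1/M\},\qquad\mathcal D(u)=\sum_{x\sim y}(|u(x)|-|u(y)|)^2+\sum_{x\in\mathcal R}|u(x)|^2,$$
where the first sum is over nearest-neighbour edges.

**Lemma 11.** *Let $\phi\ne0$ be supported in $\Lambda_\ell(x)$, and put $\theta=\|(X-z_0)\phi\|_2/\|\phi\|_2$. Then there is $u\ne0$, supported in $\Lambda_{\ell+2}(x)$, with $\mathcal D(u)\le C\sqrt\theta\,\|u\|_2^2$.*

*Proof.* We write $\|(X-z_0)\phi\|_2=\|(Y-D)\phi\|_2$, with $Y$ deterministic and $D$ diagonal, and choose points $w_0,\zeta$ as follows.

In the unitary case put $Y=e^{-id\lambda_0}S$, $D=\operatorname{diag}(v_0/\omega_x)$ and $w_0=1$. Let $g>0$ be the angular length of the gap. The spectrum of $Y$ has arguments in $[-2d\lambda_0,0]$. By the formula for $\Sigma$, the spectrum of $D$ has arguments in $[0,2\pi-2d\lambda_0-g]$. Take $\zeta=e^{-i(2d\lambda_0+g/2)}$.

In the self-adjoint case put $Y=t(J-2d)$, $D=\operatorname{diag}(v_0-\omega_x)$ and $w_0=0$. For some $g>0$, the spectra lie in $[-4dt,0]$ and in $(-\infty,-4dt-g]\cup[0,\infty)$, respectively. Take $\zeta=-4dt-g/2$.

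In either case there is a Möbius map $h(w)=\alpha+\beta/(w-\zeta)$, real on the circle or the line, such that
$$h(w_0)=0,\qquad h\le0\text{ on }\sigma(Y),\qquad h\ge0\text{ on }\sigma(D).$$
On both spectra, $|h(w)|\ge c|w-w_0|$.

Put $u=(Y-\zeta)\phi$, so that $\|u\|_2\ge c\|\phi\|_2$. The resolvent identity gives
$$(h(D)-h(Y))u=\beta(D-\zeta)^{-1}(Y-D)\phi.$$
Taking the inner product with $u$, we get
$$\langle u,|D-w_0|u\rangle+\langle u,|Y-w_0|u\rangle\le C\theta\|u\|_2^2.\tag{18}$$
The first term is at least $M^{-1}\sum_{\mathcal R}|u|^2$. In the self-adjoint case the second term equals $t\sum_{x\sim y}|u(x)-u(y)|^2$. Since $\theta$ is bounded, this finishes that case.

In the unitary case $Y=Y_1\cdots Y_d$, where $Y_k$ is $e^{-i\lambda_0}S_0$ acting on coordinate $k$. These unitaries commute, their spectral arguments lie in $[-2\lambda_0,0]$, and $2d\lambda_0<2\pi$. The joint functional calculus gives $|Y_k-1|\le C|Y-1|$. By (18),
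$$\|(Y_k-1)u\|_2^2\le C\theta\|u\|_2^2.\tag{19}$$

Write $U_e=r+itP_e$ and $U_o=r+itP_o$, acting on coordinate $k$. Here $P_e,P_o$ are Hermitian, with $2\times2$ blocks having zero diagonal and off-diagonal entries $\pm i$. With $\nu=r+it$,
$$\nu U_e^*(1-Y_k)=\nu U_e^*-\bar\nu U_o=t^2(P_e-P_o)+irt\,(2-P_e-P_o).$$
Taking the imaginary part of the quadratic form gives
$$rt\,\langle u,(2-P_e-P_o)u\rangle\le\|u\|_2\|(Y_k-1)u\|_2.$$
Each edge $\{x,y\}$ in direction $k$ is a block of $P_e$ or of $P_o$, and contributes at least $(|u(x)|-|u(y)|)^2$ to $\langle u,(2-P_e-P_o)u\rangle$. Sum over $k$ and use (19). ∎

We now verify (13). Partition $\mathbb Z^d$ into cubes of side $k=\lceil\log^2\ell\rceil$. Consider the event that every cube meeting $\Lambda_{\ell+2}(x)$ contains a site of $\mathcal R$. By (P4), for large $\ell$ it fails with probability at most
$$|\Lambda_{\ell+2}|(1-q)^k\le\ell^{-3d\kappa}.$$

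Suppose that it occurs. Join each site to a site of $\mathcal R$ in the same cube, by a path in that cube of length at most $dk$. By Cauchy–Schwarz, $\|u\|_2^2\le Ck^{d+1}\mathcal D(u)$ for all $u$ supported in $\Lambda_{\ell+2}(x)$. Lemma 11 then gives $\theta\ge2\delta_\ell$, where $\delta_\ell=ck^{-2d-2}$. So, for $|z-z_0|\le\delta_\ell$,
$$\|A\phi\|_2\ge\delta_\ell\|\phi\|_2\qquad\text{for all }\phi\text{ supported in }\Lambda_\ell(x).$$

Let $A\psi=0$ on $\Lambda_{\ell-2}(x)$, and let $R\ge0$, $s\ge1$ satisfy $R+s+2\le\ell$. Take a $1/s$-Lipschitz cutoff $\chi$ that equals 1 on $\Lambda_R(x)$ and is supported in $\Lambda_{R+s}(x)$. Then
$$\delta_\ell\|\psi\|_{2,\Lambda_R(x)}\le\|A\chi\psi\|_2=\|[A,\chi]\psi\|_2\le C_1s^{-1}\|\psi\|_{2,\Lambda_{R+s+2}(x)}.$$
Choose $s=\lceil2C_1/\delta_\ell\rceil=O(\log^{4d+4}\ell)$ and iterate from $R=0$. For large $\ell$ this gives
$$|\psi(x)|\le2^{-\lfloor\ell/(s+2)\rfloor}|\Lambda_\ell|^{1/2}\|\psi\|_{\Lambda_\ell(x)}\le M^{-2}\|\psi\|_{\Lambda_\ell(x)}.$$
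Fix one such $\ell_1\ge\ell_0$. Then (13) holds for all $z\in\Sigma$ with $|z-z_0|\le\delta_{\ell_1}$. ∎

### 5.3 Dimension one: Theorem 1(c)

Put $\Psi_k=(\psi(2k-1),\psi(2k))$. The equation $A\psi=0$ at the sites $2k$ and $2k+1$ gives $\Psi_{k+1}=T_k\Psi_k$. The transfer matrix $T_k$ is a continuous function of $(z,\omega_{2k},\omega_{2k+1})$, and $|\det T_k|=1$ [HJS, §7.1]. We use two published facts.

- For $z\notin\mathcal E$, the support of the law of $T_0$ acts irreducibly on $\mathbb C^2$, and the Lyapunov exponent is positive [HS, §§3 and 5].
- For i.i.d. matrices with compactly supported, irreducible law, $n^{-1}\mathbb E\log\|T_{n-1}\cdots T_0v\|$ converges to the Lyapunov exponent uniformly over unit vectors $v$ [BQ, Theorem 4.28].

Fix $z_1\notin\mathcal E$. By these facts and continuity, there is $n_0$ such that $\mathbb E\log\|T_{n_0-1}\cdots T_0v\|\ge1$ for all unit $v$ and all $z$ near $z_1$. Azuma's inequality for blocks of length $n_0$ gives, uniformly in these $z$ and $v$,
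$$\mathbb P(\|T_{n-1}\cdots T_0v\|<e^{cn})\le Ce^{-cn}.\tag{20}$$

Let $x\in\{2k-1,2k\}$, $n=\lfloor L/4\rfloor$ and $n'=\lfloor c_1n\rfloor$. Put
$$T_-=T_{k-1}\cdots T_{k-n},\qquad T_+=T_{k+n'-1}\cdots T_k.$$
Choose $c_1\in(0,1)$ so small that $\|T_+\|\le e^{cn}$ always.

Let $u_1,u_2$ be orthonormal right singular vectors of $T_-^{-1}$, with $u_2$ belonging to the singular value $\|T_-^{-1}\|=\|T_-\|$. They are independent of $T_+$. By (20), outside an event of probability $Ce^{-cn'}$,
$$\|T_-\|\ge e^{cn}\qquad\text{and}\qquad\|T_+u_1\|\ge e^{cn'}.$$

Let $A\psi=0$ on $\Lambda_{L-2}(x)$, with $\|\psi\|_{\Lambda_L(x)}\le1$. Write $\Psi_k=\alpha_1u_1+\alpha_2u_2$. From $\|T_-^{-1}\Psi_k\|\le\sqrt2$ we get $|\alpha_2|\le\sqrt2e^{-cn}$. Then $\|T_+\Psi_k\|\le\sqrt2$ gives $|\alpha_1|\le2\sqrt2e^{-cn'}$.

Hence $p_z(L,m)\le Ce^{-c'L}$ for some $m>0$, uniformly for $z$ near $z_1$. Cover $I$ by finitely many such arcs and apply Proposition 10. ∎
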